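\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\rr{\mathbb R}\def\cc{\mathbb C}\def\zz{\mathbb Z}
\def\la{\lambda}\def\eps{\varepsilon}
\def\im{\operatorname{Im}}\def\re{\operatorname{Re}}
\def\ord{\operatorname{ord}}\def\tr{\operatorname{tr}}
\def\sn{\operatorname{sn}}\def\cs{\operatorname{cs}}
\def\mck{\mathcal K}\def\mcf{\mathcal F}\def\mcm{\mathcal M}\def\mcr{\mathcal R}

\title{On the Birkhoff Conjecture on the sphere\\ and on the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the billiard in an analytic oval on the sphere or on the hyperbolic plane and assume that it has an analytic first integral near the boundary. We prove that the oval is a conic, provided that it has finite class: in the maximal strip of analyticity of its Lazutkin parametrization, the number of complex tangent lines through a point is bounded. No symmetry, closeness to a conic or algebraicity is assumed, and the complexified oval may have a natural boundary. We obtain the same conclusion, with no assumption on the class, when the oval continues analytically through at least one boundary point of the strip. The conjecture for arbitrary analytic ovals remains open.
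\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Main result}

Let $K=\pm1$. Equip $\cc^3$ with the bilinear form $\langle x,y\rangle=Kx_0y_0+x_1y_1+x_2y_2$. The real surface $\Sigma=\{\langle x,x\rangle=K\}$ is the sphere for $K=1$. For $K=-1$ we take its sheet $x_0>0$, the hyperbolic plane. An {\it oval} is a real-analytic simple closed curve $\gamma\subset\Sigma$ with positive geodesic curvature $\kappa$. A {\it conic} is an intersection of $\Sigma$ with a quadratic cone.

\begin{definition}
An oval is {\it integrable}, if its billiard map has a non-constant first integral that is defined for small angles of reflection and is real-analytic up to the zero angle.
\end{definition}

This holds if an interior neighborhood of $\gamma$ is foliated by caustics that depend analytically on a parameter, up to and including $\gamma$. Conics are integrable \cite{ves}. The analytic form of the Birkhoff Conjecture on $\Sigma$ asks whether they are the only integrable ovals.

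Parametrize $\gamma$ by the {\it Lazutkin parameter} $s\in\rr/2\pi\zz$, for which $ds$ is proportional to $\kappa^{2/3}$ times the length element. Let $c(s)\in\rr^3$ be the inner unit normal, so that the tangent geodesic is $\Sigma\cap c(s)^\perp$. Let
$$S=\{|\im s|<\sigma\},\qquad 0<\sigma\leq\infty,$$
be the widest strip to which $c$ extends holomorphically.

\begin{definition}
An oval has {\it finite class}, if there exists an $m$ such that for every $x\in\cc^3\setminus\{0\}$ the function $\langle x,c(s)\rangle$ has at most $m$ distinct zeros in $S/2\pi\zz$.
\end{definition}

This is the classical class of a plane curve, counted in $S$ only. The condition does not require any continuation of $c$ beyond $S$, or any smoothness on $\partial S$.

\begin{theorem}\label{main}
Every integrable oval of finite class on the sphere or on the hyperbolic plane is a conic.
\end{theorem}

Theorem \ref{main} follows from the next two theorems. We say that $\partial S$ is a {\it natural boundary}, if $\sigma<\infty$ and $c$ extends holomorphically through no point of $\partial S$.

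\begin{theorem}\label{cont}
Let an oval be integrable, let $\sigma<\infty$, and let $\partial S$ not be a natural boundary. Then the oval is a conic.
\end{theorem}

The function $p=\langle c',c'\rangle$ is proportional to $\kappa^{2/3}$. We will see that
\begin{equation}\label{ode}
c'''=-kc'-\tfrac32p'c
\end{equation}
with a function $k$ holomorphic in $S$. Set $d(s)=\min(1,\sigma-|\im s|)$. Consider the Nehari-type condition
\begin{equation}\label{neh}
\sup_S\, d^2(|k|+|p|)<\infty .
\end{equation}

\begin{theorem}\label{nat}
Let an oval be integrable and satisfy (\ref{neh}), and let $\sigma<\infty$. Let $c$ have finite non-tangential limits almost everywhere on $\partial S$. Then $\partial S$ is not a natural boundary.
\end{theorem}

\begin{remark}
These results fall short of the full conjecture. They show that a counterexample must have infinite class, and must either have a natural boundary or be entire ($\sigma=\infty$). We do not exclude these cases. We also assume an analytic integral, rather than a continuous foliation by caustics.
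\end{remark}

\subsection{Historical remarks}

The conjecture was published by Poritsky \cite{por}. He proved it under an additional hypothesis which makes the billiards in the caustics commute. Glutsyuk \cite{gl1} proved that in space forms of dimension at least three commuting billiards are confocal quadrics, by extending Berger's theorem on caustics \cite{ber}. In dimension two every smooth oval has caustics, so that route is closed.

In the Euclidean plane the conjecture was proved for totally integrable billiards by Bialy \cite{b1}, near ellipses in \cite{adk,ks,huang}, and for centrally symmetric tables with sufficiently many caustics by Bialy and Mironov \cite{bm2}. A proof of its near-boundary version for all smooth Euclidean ovals is given in two recent preprints by OpenAI \cite{oa1,oa2}. On the sphere and on the hyperbolic plane the conjecture is known for totally integrable billiards \cite{b2} and for integrals polynomial in the velocity \cite{bol,bm1,gl2}.

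Our plan follows the outline in the introduction to \cite{oa1}. The following ideas come from there:
\begin{itemize}
\item the first wall of continuation, and the obstruction at points where the curve is nearly a parabola;
\item the algebraic determination of a chain of reflections by the jets of its ends, via coalescing impacts, and its use for monodromy;
\item the role of poles of the normal;
\item the use of Brownian paths on a periodic chain, at times when the curvature is very large or very small.
\end{itemize}
The Euclidean proof is written in terms of the support function and the angle of the normal, which have no direct counterparts on $\Sigma$. We use no statement from \cite{oa1,oa2}. The above steps are proved below for $K=\pm1$.

\subsection{The wall of continuation}

An oriented geodesic is identified with its unit normal, a real point of the quadric $M=\{\langle z,z\rangle=1\}\subset\cc^3$. In Section 2 we parametrize the chords of an integrable oval by a map $z(\theta,h)\in M$. It is analytic for real $\theta$ and $|h|<h_0$, it is $2\pi$-periodic in $\theta$, and the billiard acts by $\theta\mapsto\theta+h$. Let $w(h)$ be the supremum of those $y$ for which $z$ extends meromorphically to a neighborhood in $\cc^2$ of the set $\{0\leq\im\theta\leq y\}\times\{h\}$. The line $\im\theta=w(h)$ is called the {\it wall}.

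\begin{theorem}\label{wall}
Let an oval be integrable, let $t\in(-h_0,h_0)$ and $w(t)<\infty$. Then $z$ extends meromorphically through no point $(\theta_0,t)$ of the wall.
\end{theorem}

Theorem \ref{wall} needs no assumption on the class. It is proved in Section 3. Theorem \ref{cont} is proved in Section 4, and Theorems \ref{nat} and \ref{main} in Section 5. Section 6 contains open problems.

\section{The complex billiard map and continuation along orbits}

We use the following classical facts.

(H) {\it Theorem of Hartogs and Levi} \cite{siu}. Let a function of $(x,\eta)$ be holomorphic near $\{x_*\}\times U$. Let $R(\eta)$ be the supremum of those $r$ for which it extends holomorphically to a neighborhood of $\{|x-x_*|\leq r\}\times\{\eta\}$. Then $\log R$ is superharmonic or identically $+\infty$. The same holds for meromorphic functions, and for annuli with a fixed inner circle. In particular, $w$ is superharmonic or identically $+\infty$.

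(T) If $v$ is superharmonic near $t\in\rr$ and $E$ is countable, then $v(t)$ is the lower limit of $v(h)$ as $h\to t$ along $\rr\setminus E$ \cite[section 3.8]{ran}.

(D) Subharmonic functions on a planar domain with a common majorant $\Phi$ such that $(\log^+\Phi)^2$ is integrable are uniformly bounded above on compact subsets \cite{dom}.

\subsection{Action-angle coordinates}

By the Frenet equations and the definition of $s$, the determinant of $c,c',c''$ is a non-zero constant. Normalize the determinant $[\cdot,\cdot,\cdot]$ so that $[c,c',c'']=1$. Differentiating this equality and $\langle c,c\rangle=1$ gives (\ref{ode}). The Gram determinant of $c,c',c''$ is a constant $K_0\neq0$. This equality and its derivative read
\begin{equation}\label{gram}
kp^2+\tfrac12pp''-\tfrac14p'^2-p^3=K_0,\qquad p'''+(4k-6p)p'+2k'p=0 .
\end{equation}

The incoming and outgoing geodesics at the point $\gamma(s)$ are
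$$z_\pm=Cc(s)\pm\rho c'(s),\qquad C^2+p(s)\rho^2=1 .$$
The invariant area form $\omega_z(\xi,\xi')=[z,\xi,\xi']$ on $M$ pulls back to $(\rho/C)\,d\rho\wedge ds$.

We write the billiard map as $T(s,\rho)=(s_1,\rho_1)$. The relation $[z_+,c(s_1),c'(s_1)]=0$ and (\ref{ode}) give $\rho=x+O(x^3)$, where $x=(s_1-s)/2$. For a fixed midpoint $(s+s_1)/2$, replacing $x$ by $-x$ turns $\rho$ into $-\rho_1$. Hence $T$ is holomorphic near $(s,0)$ whenever $c$ is holomorphic at $s$, and
\begin{equation}\label{step}
s_1=s+2\rho+O(\rho^3/d^2),\qquad \rho_1=\rho+O(\rho^4/d^3).
\end{equation}
Under (\ref{neh}), rescaling by $d=d(s)$ shows that (\ref{step}) holds uniformly for $s\in S$ and $|\rho|\leq\eps d$, with some $\eps>0$.

Let the oval be integrable. By (\ref{step}), after subtracting a constant the integral has the form $a\rho^m+O(\rho^{m+1})$ with a constant $a\neq0$. Extracting a root gives an analytic integral $I=\rho+O(\rho^2)$. On its level circles the invariant form $\omega/(I\,dI)$, normalized to have period $2\pi$, defines an angle $\theta$. The map $T$ shifts $\theta$ by $h=2I+O(I^2)$. Thus we get analytic coordinates $(\theta,h)$:
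$$s=u(\theta,h),\qquad\rho=\rho(\theta,h).$$
We normalize $\theta$ so that $u-\theta$ has zero mean.

Every integral is a function of $h$, and the involution $\rho\mapsto-\rho$ conjugates $T$ to $T^{-1}$. Therefore $u=\theta+O(h^2)$ is even in $h$, and $\rho=h/2+O(h^3)$ is odd. The formula
\begin{equation}\label{zdef}
z(\theta\pm h/2,h)=Cc(u)\pm\rho c'(u)
\end{equation}
defines the map $z$. Decreasing $h_0$, we may assume that it is holomorphic for $|h|<h_0$ and small $|\im\theta|$. One has
\begin{equation}\label{area}
\begin{gathered}
z(\theta,-h)=z(\theta,h),\qquad z(\theta,0)=c(\theta),\\
z^*\omega=\mu(h)\,dh\wedge d\theta,\qquad \mu(h)=h/4+O(h^2).
\end{gathered}
\end{equation}

\subsection{Continuation along orbits}

\begin{lemma}\label{prop}
Let $D$ be a disk centered at $x_0$. Let $F(x,v)=(x+v+O(v^2),v+O(v^2))$ be holomorphic near $D\times\{0\}$. Let $Z$ be holomorphic near $(x_0,0)$, with $Z(x,0)=(x,0)$ and $F(Z(x,\eta))=Z(x+\eta,\eta)$. Then $Z$ extends holomorphically to a neighborhood of $D\times\{0\}$.
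\end{lemma}
\begin{proof}
Let $D'\subset D$ be the largest concentric disk for which this holds, and suppose that $x_1\in\partial D'\cap D$. The second coordinate of $Z$ is $\eta+O(\eta^2)$. Hence there is an $r>0$ such that for $x\in D'$ near $x_1$ and small $\eta$ the iterates $F^nZ(x,\eta)$, $|n\eta|\leq r$, are defined.

Fix a small $\beta>0$ and then a sufficiently small $\eps>0$. Let $x_*\in D'$ be the point of the radius through $x_1$ at distance $\eps$ from $x_1$. Let $R(\eta)$ be as in (H). Then $R(\eta)\geq\eps-o(1)$ as $\eta\to0$.

Let $\eta$ make an angle at least $\beta$ with the tangent to $\partial D'$ at $x_1$. Each $x$ with $|x-x_*|<2\eps$ is sent to a fixed compact subset of $D'$ by a shift $n\eta$ with $|n\eta|=O(\eps/\beta)$. The formula $Z(x,\eta)=F^{-n}Z(x+n\eta,\eta)$ gives $R(\eta)\geq2\eps$. The mean value inequality for $\log R$ now gives $R(0)>\eps$. So $Z$ extends through every such point $x_1$, a contradiction.
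\end{proof}

Apply Lemma \ref{prop} to $F=T$ in the coordinates $(s,2\rho)$. We get that $z$ is holomorphic near $S\times\{0\}$, so $w(0)\geq\sigma$. We also get that $z$ extends through $(s_0,0)$, whenever $c$ extends holomorphically through $s_0\in\partial S$.

\begin{lemma}\label{orbit}
Let $\sigma<\infty$ and let (\ref{neh}) hold. There is an $A$ with the following property. Let $h$ be small, $\im h\geq\phi|h|>0$. Then $u$ and $\rho$ extend holomorphically to $\im\theta\geq0$, $y:=\sigma-\im\theta\geq A|h|/\phi$, and
\begin{equation}\label{est}
|u-\theta|\leq \frac{A|h|^2}{\phi^2y},\qquad |2\rho-h|\leq\frac{A|h|^3}{\phi y^2}.
\end{equation}
Moreover, $w(h)\geq\sigma-A'|h|$ for all small $h$ and some constant $A'$.
\end{lemma}
\begin{proof}
Iterate $T$, starting near the real axis. Each step decreases $y$ by at least $\phi|h|$. As long as $|u-\theta|\leq y/2$ and $|\rho|\leq|h|$, summing the errors in (\ref{step}) gives (\ref{est}), with a constant independent of $A$ in place of $A$. For large $A$ these bounds keep both conditions true while $y\geq A|h|/\phi$. This proves the first statement.

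Since $z$ is even in $h$, the subharmonic function $\sigma-w$ is at most $A|h|/|\sin\arg h|$. Apply (D) to $r^{-1}(\sigma-w(rh))$ on the annulus $1/2<|h|<2$. This proves the second statement.
\end{proof}

\begin{lemma}\label{quiet}
Let $\partial S$ be a natural boundary and let (\ref{neh}) hold. There is no sequence $s_j\in S$, $\im s_j>0$, $d_j=d(s_j)\to0$, such that $d_j^2k(s_j+d_jx)$ and $d_j^2p(s_j+d_jx)$ tend to zero locally uniformly on $\{\im x<1\}$.
\end{lemma}
\begin{proof}
Suppose the contrary. Move the origin to $s_j+id_j\in\partial S$ and divide $s,\rho,\theta,h$ by $d_j$. The rescaled equation (\ref{ode}) tends to $c'''=0$ on the lower half-plane. Hence $T$ tends to the map $(s,\rho)\mapsto(s+2\rho,\rho)$, locally uniformly where $\rho\neq0$ and both impacts lie in this half-plane.

Fix small $\phi,\eps>0$ and a large $D$. Let $|h|=1$, $\im h\geq\phi$. Start at a large fixed depth $y$, where (\ref{est}) holds, and apply $T$ at most $O(y/\phi)$ times. The resulting error in $u-\theta$ is $O(\phi^{-2}y^{-1})+o(1)$ as $j\to\infty$. So for large $y$ and $j$ the functions $u,\rho$ extend to $\im\theta\leq-\eps$, $|\re\theta|\leq2D$. By (\ref{zdef}), $z$ extends a distance $\im h/2$ higher.

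Let $R(h)$ be the radius of meromorphy of $z$ about the point $-iD$. On the unit circle one has $R\geq D+|\im h|/2-\eps$ where $|\im h|\geq\phi$. One has $R\geq D-A'$ everywhere on it, by Lemma \ref{orbit}. By (H),
$$\log R(0)\geq\log D+D^{-1}\big(1/\pi-O(\phi+\eps)\big)-O(D^{-2})>\log D .$$
Thus $c$ extends meromorphically through a point of $\partial S$, a contradiction.
\end{proof}

\section{Chains of reflections. Proof of Theorem \ref{wall}}

Set $z_n=z(\theta+nh,h)$. We regard points of $M$ as projective lines. The lines $z_{n-1}$ and $z_n$ meet at a point $x_n$ of $\gamma$, and the tangent line to $\gamma$ there is $z_{n-1}+z_n$. Both facts, that $x_n$ traces a curve and that $z_{n-1}+z_n$ is tangent to it, are algebraic differential relations between $z_{n-1}$ and $z_n$. All the fields below contain $\cc(\theta,h)$, and the derivations are $\partial_\theta$ and $\partial_h$.

\subsection{A chain is algebraic over its ends}

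Fix $N\geq2$. Let $\mck_r$ be the field generated by the derivatives of order at most $r$ of $z_0,\dots,z_N$. Let $\mcf_r$ be the similar field for $z_0$ and $z_N$ only.

\begin{proposition}\label{alg}
For every large $r$ the field $\mck_r$ is algebraic over $\mcf_r$.
\end{proposition}
\begin{proof}
{\it Step 1: finite generation.} Write the mirror near $x_j$ as the graph of a function of an affine coordinate $\xi_j$. The $(r+1)$-st derivative $m_j$ of this function at $x_j$ lies in $\mck_r$. Its lower derivatives lie in $\mck_{r-1}$. Differentiating the reflection $r\geq2$ times gives
$$\partial^rz_j=DT\,\partial^rz_{j-1}+m_j\,(d\xi_j)^r\otimes e_j+\dots .$$
Here $e_j\neq0$ is the derivative of $z_j$ with respect to the slope of the mirror. The matrix $DT$, the coefficients of $d\xi_j$ and $e_j$, and the omitted terms lie in $\mck_{r-1}$.

Composing these formulas, we express $\sum_jm_j(d\xi_j)^r\otimes DT^{N-j}e_j$ through elements of $\mck_{r-1}\mcf_r$. The form $d\xi_j$ is proportional to $d\theta+(j-\frac12)dh+O(h)$. So these forms are pairwise non-proportional, and their $r$-th powers are linearly independent for $r\geq N$. Hence $m_j\in\mck_{r-1}\mcf_r$ and $\mck_r=\mck_{r-1}\mcf_r$. Therefore $\mck_r=\mck_N\mcf_r$ for all $r\geq N$. It remains to show that $\mck_N$ is algebraic over $\mcf=\bigcup\mcf_r$.

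{\it Step 2: a deformation.} Suppose that it is not. Let $y$ be the list of generators of $\mck_N$. Its algebraic relations over $\mcf$ define a variety $Y$ of positive dimension. By Step 1 the derivatives of $y$ are rational functions of $y$ over $\mcf$. They define a completely integrable Pfaffian system on $Y$. Choose a generic real $\theta_0$. There is a polydisk $\Delta$ centered at $(\theta_0,0)$ such that for $(\theta,h)\in\Delta$, $h\neq0$, the point $y(\theta,h)$ is a smooth point of $Y$ at which the system is regular.

Take $h_1\neq0$ with $N|h_1|$ much smaller than the size of $\Delta$. Take an arc with non-zero velocity in the fiber of $Y$ through $y(\theta_0,h_1)$, and integrate the system. We get a family of solutions $y^\eps$, $y^0=y$. They satisfy all the differential relations of $y$ over $\mcf$. Thus they are chains of reflections in some mirrors $\gamma_1^\eps,\dots,\gamma_N^\eps$, with the same ends $z_0,z_N$.

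The Taylor coefficients of $y^\eps$ in $\eps$ satisfy linear systems that are regular on $\Delta\cap\{h=h_1\}$. Hence the Taylor coefficients of all the mirrors are holomorphic on a common disk around $s=\theta_0$, of size comparable with that of $\Delta$. Truncate the mirrors at order $N$ in $\eps$. By analytic continuation, the composition of the $N$ reflections equals $T^N$ modulo $\eps^{N+1}$ at $z(\theta,h)$, for $\theta$ near $\theta_0$ and all small $h\neq0$.

{\it Step 3: the limit $h\to0$.} Near the curve $c$ use the coordinates $(s,P)$ on $M$ given by $z\parallel c(s)-Pc''(s)$. Then $z(\theta,h)$ has $P\sim h^2/8$. The curve of tangent lines of $\gamma_j^\eps$ is a graph $P=\eps V_j(s)+O(\eps^2)$. Put $\eps=\eps'h^2/8$ with $\eps'$ small. The $j$-th reflection increases $s$ by $h\sqrt{1-\eps'V_j(s)}+O(h^2)$ and changes $P$ by $O(h^3)$. As $h\to0$ we get
$$\sum_{j=1}^N\sqrt{1-\eps'V_j(s)}=N+O(\eps'^{N+1}).$$
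So the first $N$ power sums of the numbers $V_j(s)$ vanish, and all $V_j$ are zero. Thus the mirrors, and with them the chain, do not move to first order in $\eps$. This contradicts the choice of the arc.
\end{proof}

\subsection{Absence of ramification}

Let $\mck$ be the differential field generated by all the $z_n$, $n\in\zz$, and let $\overline\mck$ be its algebraic closure. An automorphism of $\overline\mck$ is called {\it local}, if it commutes with the derivations and fixes $\theta$, $h$ and all but finitely many of the $z_n$.

\begin{proposition}\label{mono}
A local automorphism fixes all the $z_n$.
\end{proposition}
\begin{proof}
The shift $\theta\mapsto\theta+h$ and the involution $\iota:h\mapsto-h$ act on $\mck$ by $z_n\mapsto z_{n+1}$ and $z_n\mapsto z_{-n}$. Conjugation by their extensions to $\overline\mck$ preserves the set of local automorphisms. Suppose that the proposition is false. After a shift we get a local $g$ that fixes $z_n$ for $n\leq0$ and for $n>m$, with $\tilde z:=gz_1\neq z_1$.

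{\bf Claim.} {\it The involution $\iota$ has an extension fixing $\tilde z$.}

Near $(\theta_*,0)$, with $\theta_*$ generic, $\tilde z$ is a convergent Puiseux series in $h$. The projective point $\tilde x=gx_1$ lies on the line $z_0$ and traces a curve $\tilde\gamma$. The line $\tilde z$ is the reflection of $z_0$ in $\tilde\gamma$ at $\tilde x$. The point $\tilde x(\theta,0)$ lies on the line $c(\theta)$. It is non-constant, since these lines have no common point. So it parametrizes $\tilde\gamma$ regularly.

Suppose that $c(\theta)$ is identically tangent to $\tilde\gamma$ at this point. Then $\tilde\gamma$ is the envelope $\gamma$, and $\tilde x$ is $x_1$ or $x_0$. So $\tilde z$ is $z_1$ or $z_{-1}$. The second case is impossible too, since $g$ is injective and fixes $z_{-1}$.

Hence $c(\theta)$ is transversal to $\tilde\gamma$ for generic $\theta$. Then $\tilde z$ is a meromorphic function of $z_0$, and so it is even in $h$. The claim is proved.

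With this extension, $g'=\iota g\iota^{-1}$ is local and $g'z_{-1}=\tilde z$. The automorphism $g'^{-1}g$ sends $z_1$ to $z_{-1}$ and fixes $z_n$ for $|n|>m$. Shifting and inverting it, we obtain the following.

$(*)$ For every $n\geq m$ some local automorphism sends $z_n$ to $z_{n+2}$ and fixes all $z_i$ with $i\leq0$.

Let $\mck^-$ be the differential field generated by the $z_i$, $i\leq0$. By $(*)$, $z_m$ has infinitely many conjugates over $\mck^-$, so it is not algebraic over $\mck^-$.

On the other hand, $(*)$ shows that the fields $\mcf_r$ for $N=n$ and for $N=n+2$ have the same finite transcendence degree. By Proposition \ref{alg}, for large $r$ the same is true for the two nested fields $\mck_r$. Thus $z_{n+1}$ is algebraic over the differential field generated by $z_0,\dots,z_n$. By shifting and induction, every $z_j$ is algebraic over $\mck^-$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wall}]
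Suppose that $z$ extends through $(\theta_0,t)$. Since $w$ is lower semicontinuous, for some $\delta>0$ the map $z$ is meromorphic on the column
$$|\re(\theta-\theta_0)|<\delta,\quad 0\leq\im\theta<w(t)+\delta,\quad|h-t|<\delta .$$
We show that $w(h_1)\geq w(t)+\delta$ for every real $h_1$ with $|h_1-t|<\delta$ and $h_1/\pi$ irrational. This contradicts (T).

Suppose that $w(h_1)<w(t)+\delta$. The orbit of any point $\theta_1$ of the wall of $h_1$ meets the column modulo $2\pi$, in the past and in the future. By Proposition \ref{alg}, the branch of $z$ coming from below is algebraic over the field $\mcm$ of meromorphic germs at $(\theta_1,h_1)$.

The points of this wall through which the branch does not extend form a discrete set. Indeed, they lie on the discriminant curve of its equation. If that curve contains the line $h=h_1$, then the ramification of the branch along this line is constant outside a discrete set, and it is trivial below the wall. So these points form a finite set modulo $2\pi$. It is non-empty, by the definition of $w$.

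Take $\theta_1$ in this set. Since $h_1/\pi$ is irrational, all but finitely many $z_n$ belong to $\mcm$, while $z_0$ does not. Take an automorphism of $\overline\mcm$ over $\mcm$ that moves $z_0$. It preserves $\overline\mck$, since by Proposition \ref{alg} the field $\mck$ is algebraic over $\mck\cap\mcm$. Its restriction is local. This contradicts Proposition \ref{mono}.
\end{proof}

\section{Poles of the normal. Proof of Theorem \ref{cont}}

In the conditions of Theorem \ref{cont}, $c$ extends through a point of $\partial S$. By real symmetry we may take this point on the upper boundary line. Lemma \ref{prop} and Theorem \ref{wall} give $w(0)>\sigma$. Thus $z$ is meromorphic near $\overline S\times\{0\}$. By the definition of $\sigma$, the function $c$ has poles on both boundary lines.

\begin{lemma}\label{pole}
Every pole $s_0\in\partial S$ of $c$ is simple, and $c(2s_0-s)=-c(s)$.
\end{lemma}
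\begin{proof}
Let $\im s_0=\sigma$, and move the origin to $s_0$.

{\it Step 1: the exponents.} All solutions of the scalar equation (\ref{ode}) are meromorphic, so its singularities are Fuchsian. Hence $k=k_0s^{-2}+O(s^{-1})$ and $p=p_0s^{-2}+O(s^{-1})$. In particular, (\ref{neh}) holds. In a suitable basis the components of $c$ are $s^{\la}(1+O(s))$, where $\la$ runs over three distinct integer roots of
$$\la(\la-1)(\la-2)+k_0\la-3p_0=0.$$
At least one root is negative. If $p_0\neq0$, then $k_0=p_0-2$ by (\ref{gram}). Thus for some integer $m\geq1$ we have one of two cases.

Case 1: $p_0=0$, and the roots are $-m$, $0$, $m+3$.

Case 2: $p_0=-m^2$, and the roots are $-m$, $m$, $3$.

{\it Step 2: the homogeneous limit.} Replace $\theta,h,u,\rho$ by their multiples by $\eps\to0$. By (\ref{est}), on an open set of $(\theta,h)$ the component of $z$ with exponent $\la$ is comparable to $\eps^\la$. Hence its lowest homogeneous part $Z_\la$ is a rational function of degree $\la$.

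Put $\zeta=\theta/h$, and denote the limits of $u/h$ and $\rho/u$ by $U(\zeta)$ and $r(\zeta)$. Formulas (\ref{zdef}) and (\ref{area}) become
\begin{equation}\label{model}
Z_\la(\zeta\pm\tfrac12,1)=U^\la(C\pm\la r),\qquad C^2+p_0r^2=1,\qquad U^3rr'/C=-\tfrac14 .
\end{equation}
So $r/C$ and $U^{2m}$ are rational functions, and $r\sim1/(2\zeta)$ at infinity. A subscript minus will denote the value at $\zeta-1$. We have
\begin{equation}\label{shift}
U_-^\la(C_-+\la r_-)=U^\la(C-\la r).
\end{equation}
Let $o$ and $o_-$ be the orders of $U$ at $\zeta$ and at $\zeta-1$.

{\it Step 3: Case 1 is impossible.} Here $C=1$ and $r$ is rational. Choose a pole $\zeta$ of $r$ such that $\zeta-1$ is not a pole. Taking orders in (\ref{shift}) gives $\la(o-o_-)>0$ both for $\la=-m$ and for $\la=m+3$. This is absurd.

{\it Step 4: Case 2.} The function $W=(C+mr)/(C-mr)=(C+mr)^2$ is rational, and $W-1$ has a simple zero at infinity. By (\ref{model}), $U^3$ is a constant multiple of $W^{3/2}/((W-1)W')$. Put $j=\ord W$. If $j\neq0$, then $o=(|j|+2)/6$. If $j=0$, then $o\leq0$, and $o<0$ where $W=1$. Formula (\ref{shift}) with $\la=m$ gives
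\begin{equation}\label{ord}
2m(o-o_-)=j+j_- .
\end{equation}

Follow a sequence $\zeta+\zz$ from left to right. Initially $j=o=0$. At the first term with $j\neq0$, (\ref{ord}) gives $m(|j|+2)=3j$. Hence $(m,j)=(1,1)$ or $(2,4)$. If two consecutive terms have non-zero $j$, then $m(|j|-|j_-|)=3(j+j_-)$. Since $m<3$, this forces $j=-j_-$. If $j_-\neq0$ and $j=0$, then $o\leq0$ forces $j_-<0$, and (\ref{ord}) gives $o=0$. From then on the argument repeats.

Thus $o\geq0$ everywhere, and $W\neq1$ on $\cc$. So $W$ has degree one. Therefore $m=1$, the exponents are $-1,1,3$, and $U^2$ has a simple zero.

{\it Step 5: the symmetry.} The affine coordinates of the projective curve $[c]$ are $X(s)=s^2+\dots$ and $Y(s)=s^4+\dots$. Let $s\mapsto s^*$ be the involution that preserves $X$. By (\ref{zdef}), $X(u)$ and $Y(u)$ are meromorphic functions of $(\theta,h)$ near the origin. Outside a finite set of values of $\zeta$, $X(u)/h^2$ tends to $U^2$ as $h\to0$.

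Fix a small $h$, and let $\zeta$ go around the simple zero of $U^2$ along a fixed small circle. Then $X(u)$ goes once around zero. So $u$ continues to $u^*$, while $Y(u)$ returns to its value. Hence $Y(s^*)=Y(s)$, and $c(s^*)=\pm c(s)$. The equality $[c,c',c'']=1$ now gives $(ds^*/ds)^3=\pm1$. Thus $s^*=-s$. The sign is minus, since the pole is simple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cont}]
The symmetries about a pole $s_0$ and about $\bar s_0$ extend $c$ meromorphically to $\cc$. All its poles are simple and are centers of symmetry of $[c]$. The map $[c]$ has the periods $2\pi$ and $4i\sigma$. Let $G$ be the group of all transformations $s\mapsto\pm s+b$ that preserve $[c]$. Then $\cc/G$ is a Riemann sphere with four branch points, and every pole lies over one of them.

The induced map $\cc/G\to\mathbb{CP}^2$ meets the conic $\langle z,z\rangle=0$ only at the poles. Each such intersection is simple, since $\langle(s-s_0)c,(s-s_0)c\rangle=(s-s_0)^2$ is a local coordinate on $\cc/G$. By B\'ezout's theorem the map has degree at most two. Its image is not a line. Hence $[c]$ is a conic, and so is its dual curve $\gamma$.
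\end{proof}

\section{Natural boundaries. Proof of Theorems \ref{nat} and \ref{main}}

In Subsections 5.1--5.4 we assume the conditions of Theorem \ref{nat} and suppose that $\partial S$ is a natural boundary. Then $p$ is non-constant. Let $2\pi/\nu$ be its least period. Fix $t=2\pi/q$, where $q$ is a sufficiently large multiple of $\nu$.

\subsection{The complex curve of periodic orbits}

Set $\mcr=\{|\im\theta|<w(t)\}$.

\begin{lemma}\label{ring}
The function $u(\cdot,t)$ extends to a holomorphic map $\mcr\to S$. In particular, $w(t)\leq\sigma$.
\end{lemma}
\begin{proof}
By (\ref{zdef}), the projective curve $[c(u)]$ is meromorphic on $\mcr$. So is $(du/d\theta)^6$, since $[c,c',c'']=1$. Take the widest strip on which $u$ is holomorphic and $S$-valued, and let $\theta_1\in\mcr$ be a point of its boundary. At $\theta_1$ the function $u$ has a Puiseux expansion, possibly with a logarithm.

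On a half-disk $\im u$ is bounded. So the only possible unbounded term of $u$ is a real multiple of $\log(\theta-\theta_1)$. It cannot occur, since $[c(u)]$ has a limit, while $[c]$ is periodic and non-constant on horizontal lines. Hence $u$ has a limit $u_1\in\overline S$.

If $u_1\in\partial S$, then inverting the expansion represents $c$ near $u_1$ by a Puiseux series. Then $c$ extends through nearby points of $\partial S$, which is impossible. So $u_1\in S$, and $u$ extends through $\theta_1$, because $[c]$ is an immersion. This proves the first statement. The second one holds since the mean of $\im u$ along a horizontal line equals $\im\theta$.
\end{proof}

From now on $z_n=z(\theta+nt,t)$, $n\in\zz/q\zz$. Let $u_n,\rho_n,C_n$ be the values of $u,\rho,C$ at $(\theta+(n-\frac12)t,t)$. Set
$$c_n=c(u_n),\qquad v_n=\rho_nc'(u_n)=\tfrac12(z_n-z_{n-1}),\qquad R_n\xi=2\langle\xi,c_n\rangle c_n-\xi .$$
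Then $z_n=R_nz_{n-1}$, $C_n=\langle z_n,c_n\rangle$ and $\langle v_n,v_n\rangle=p(u_n)\rho_n^2=1-C_n^2$.

Let $\sn,\cs$ mean $\sin,\cos$ for $K=1$ and $\sinh,\cosh$ for $K=-1$. For real $\theta$ the length $\Lambda$ of the closed orbit is constant, since orbits are critical points of the length. It is less than the length $|\gamma|$ of the oval and tends to it as $q\to\infty$. On the sphere $|\gamma|<2\pi$, and so $\Lambda\notin\pi\zz$ for large $q$.

Unfolding the orbit shows that $\Pi=R_q\cdots R_1$ fixes $z_0$ and acts on $z_0^\perp$ as $(-1)^q$ times the translation by $\Lambda$. Hence
\begin{equation}\label{hol}
\tr\Pi-3=2(-1)^q\cs\Lambda-2\neq0 .
\end{equation}
The projector onto $z_0$ is therefore a polynomial in $\Pi$ with constant coefficients. By analytic continuation, {\it on all of $\mcr$ the matrices $z_nz_n^{\top}$ are fixed polynomials in $c_1,\dots,c_q$.}

Differentiating the reflection law gives
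\begin{equation}\label{du}
du_n=-\rho_n^{-2}[dz_{n-1},c_n,v_n],\qquad dz_n=(R_n+\rho_n^{-3}E_n)\,dz_{n-1},
\end{equation}
where $E_n\xi=-2[\xi,c_n,v_n]\,(\langle z_{n-1},v_n\rangle c_n+C_nv_n)$. The return map $F=T^q$ on $M$ acts by $\theta\mapsto\theta+q(h-t)$. By (\ref{area}),
\begin{equation}\label{twist}
(DF-\mathrm{Id})\,\xi=\frac q{\mu(t)}\,[z_0,\xi,z_0']\,z_0',\qquad\xi\in T_{z_0}M,
\end{equation}
where $z_0'=dz_0/d\theta$. Consider the polynomial
$$\mathcal P(\theta;a_1,\dots,a_q)=\tr\big((R_q+a_qE_q)\cdots(R_1+a_1E_1)\big)-3 .$$
It is affine in each $a_n$. Since $E_nz_{n-1}=0$ and $DF$ is unipotent, one has
\begin{equation}\label{trace}
\mathcal P(\theta;\rho_1^{-3},\dots,\rho_q^{-3})=0 .
\end{equation}
Identities (\ref{du})--(\ref{trace}) hold on $\mcr$ by analytic continuation.

\subsection{Mirrors of zero and infinite curvature}

Let $A,Z\subset\zz/q\zz$ be disjoint, and let $Y$ be the complement of their union. Substitute $a_n=0$ for $n\in Z$ and $a_n=\rho_n^{-3}$ for $n\in Y$ into $\mathcal P$. Let $G_{A,Z}(\theta)$ be the coefficient of $\prod_{n\in A}a_n$ in the result.

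\begin{lemma}\label{pattern}
Let $A$ and $Z$ be invariant under the shift by $q/\nu$, and let $A\cup Z\neq\emptyset$. Then $G_{A,Z}\not\equiv0$.
\end{lemma}
\begin{proof}
If $Z=\zz/q\zz$, this is (\ref{hol}). Otherwise take a real $\theta$. Let $L_n$ be the lengths of the chords, $\delta_n$ the angles of reflection and $\kappa_n$ the curvatures at the impacts. After rescaling the variables, the second variation of the length is
$$H(\xi)=\sum_n\frac{(\xi_n^2+\xi_{n+1}^2)\cs L_n+2\xi_n\xi_{n+1}}{\sn L_n}-\sum_n\frac{2\kappa_n}{\sin\delta_n}\xi_n^2 .$$
Multiplying $a_n=\rho_n^{-3}$ by a number amounts to multiplying $\kappa_n$ by the same number. The determinant of a periodic Jacobi matrix is a non-zero multiple of the trace of its monodromy minus two, and the factor depends only on the off-diagonal entries. Hence $G_{A,Z}$ is a non-zero multiple of $\det H'$. Here $H'$ is obtained from $H$ by putting $\kappa_n=0$ on $Z$ and restricting to the vectors supported in $Y\cup Z$.

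The form $H$ has positive off-diagonal entries and a positive null vector, given by the family of periodic orbits. By the Perron--Frobenius theorem it is negative definite on every proper set of coordinates. So $H'$ is negative definite on $Y$.

The set $Z$ splits into runs of consecutive indices. The {\it length} of a run is the total length of the chords having an end in it. On a run, the substitution $\xi_n\mapsto(-1)^n\xi_n$ turns $H'$ into the index form of a geodesic of this length, on broken Jacobi fields vanishing at the ends. It is positive definite if $K=-1$ or if the length is less than $\pi$. If this holds for all runs, then $H'$ is positive definite on $Z$ and negative definite on $Y$, hence non-degenerate.

Every run has length at most $\Lambda/\nu$. So only the case $K=1$, $\nu=1$, $|\gamma|>\pi$ remains. Let $\ell(\theta,b)$ be the length of the arc $\gamma([\theta,\theta+b])$, $0\leq b\leq2\pi$. For no $b$ is it identically equal to $\pi$: otherwise $b$ would be a period of $p$, so $b\in\{0,2\pi\}$. By analyticity and compactness, the measure of $\{\theta:|\ell(\theta,b)-\pi|\leq\eps\}$ tends to zero with $\eps$, uniformly in $b$.

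The length of a run is $\ell(\theta+\mathrm{const},b)+O(t)$ for some $b$. The number of runs whose length can exceed $3$ is bounded independently of $q$. Hence for large $q$ there is a $\theta$ at which no run has length in $[\pi,\pi+2\max L_n]$.

Since $\Lambda<2\pi$, at most one run is then longer than $\pi$. If there is none, we are done. If there is one, the form on it is non-degenerate and has index one. So $H'$ has at least $|Z|-1$ positive eigenvalues. This run with its two extreme indices removed is still longer than $\pi$. It supports a negative vector that is $H'$-orthogonal to all vectors supported in $Y$. So $H'$ has at least $|Y|+1$ negative eigenvalues, and it is non-degenerate.
\end{proof}

\subsection{The curvature along a Brownian path}

We use the Brownian motion of the hyperbolic metric of a strip. Its time $\tau$ is normalized so that almost surely the Euclidean distance to the boundary is $e^{-\tau+o(\tau)}$. The symbol $\|\cdot\|$ on $\cc^3$ denotes the Hermitian norm.

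\begin{lemma}\label{bm}
Let $s(\tau)$ be the Brownian motion in $S$. Almost surely on the event $\liminf|p(s(\tau))|/\|c'(s(\tau))\|^2>0$ the following statements hold:

(i) $\log^+|p(s(\tau))|=o(\tau)$;

(ii) for every $B>1$ the time spent in $\{B^{-1}\leq|p|\leq B\}$ before $\tau$ is $o(\tau)$.
\end{lemma}
\begin{proof}
Let $s_0=s(0)$, and let $s_{j+1}$ be the first exit of the path from the hyperbolic unit disk centered at $s_j$. The durations of these steps are independent and identically distributed, with finite variance. So it suffices to argue with the number of steps in place of time. Call $j$ {\it bad}, if $p$ has a zero at hyperbolic distance at most $3$ from $s_j$. Otherwise call it {\it good}.

{\bf Claim.} {\it Almost surely on our event, the bad indices have density zero.}

By (\ref{ode}) and (\ref{neh}), the norms of $c,c',c''$ are $O(d^{-a})$ for some $a$. Since $[c,c',c'']=1$, also $\|c'\|^{-1}=O(d^{-2a})$. So for some $a'$ one has $|p|/\|c'\|^2=O(d)$ within distance $d^{a'}$ of a zero of $p$. One has $\log(1/d(s_j))=O(j)$. Hence, if $j$ is bad, the path enters such a small disk during the next five steps with conditional probability at least $\mathrm{const}/j$.

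On our event this happens only finitely many times. Apply the conditional Borel--Cantelli lemma to each residue class of $j$ modulo $5$. It shows that the sum of $1/j$ over the bad indices converges. This implies the claim.

Put $\|p\|_s=|p|+d|p'|+d^2|p''|$. The second equation in (\ref{gram}) is linear in $p$, and its coefficients are bounded after rescaling by $d$. So $\log\|p\|_s$ changes by $O(1)$ over bounded hyperbolic distances. By compactness and Hurwitz's theorem, if $j$ is good, then $|p|$ is comparable to $\|p\|_{s_j}$ within distance $2$ of $s_j$.

Put $Y_j=\log|p(s_j)|$ for good $j$ and $Y_j=\log\|p\|_{s_j}$ for bad $j$. Put $D_j=\log|p(s_{j+1})/p(s_j)|$ for good $j$ and $D_j=0$ for bad $j$. The $D_j$ are bounded martingale differences. The increments $Y_{j+1}-Y_j$ are bounded, and they equal $D_j$ when $j$ and $j+1$ are good. By the claim and the law of large numbers, $Y_j=o(j)$. This proves (i).

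Apply Taylor's formula to the strictly convex function $\sqrt{1+Y_j^2}$ and sum over $j\leq J$. The linear terms form a martingale with bounded increments. Hence for every $B$
\begin{equation}\label{occ}
\sum_{j\leq J,\ |Y_j|\leq B}D_j^2=o(J).
\end{equation}

For good $j$ with $|Y_j|\leq B$ and $d(s_j)$ small, the conditional variance of $D_j$ is bounded below by a positive constant. Indeed, otherwise there would be a sequence of centers tending to $\partial S$ along which $p$, in the rescaled coordinate, tends to a non-zero constant. By (\ref{gram}), the convergence is locally uniform on the half-plane, and $d^2k\to0$ there. This contradicts Lemma \ref{quiet}.

By (\ref{occ}) and the law of large numbers, these indices $j$ have density zero. This proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{nat}}

Let $\theta(\tau)$ be the Brownian motion in $\mcr$. All the statements below hold almost surely. We use the following principle. If a non-constant meromorphic function has a limit along the path, then this limit avoids any prescribed countable set. Indeed, the image of the path is a time-changed planar Brownian path, and points are polar.

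{\it Step 1: the geometry of the orbit converges.} By Lemma \ref{ring}, $u_n(\theta(\tau))$ is a Brownian path in $S$ run with a clock $\tau_n(\tau)$. One has $d\tau_n/d\tau\leq1$, by the Schwarz--Pick lemma. This path converges to a point of $\overline S$. Let $\mathcal E$ be the set of those $n$ for which the limit lies on $\partial S$.

A holomorphic function with non-tangential limits almost everywhere has limits along almost every Brownian path \cite[chapter 4]{dur}. Hence all the $c_n$ converge. By Subsection 5.1, so do $z_n$, $v_n$, $C_n$, $R_n$ and $E_n$. The limit of $\langle v_n,v_n\rangle=p(u_n)\rho_n^2$ is non-zero. For $n\notin\mathcal E$ the function $\rho_n$ has a finite non-zero limit. For $n\in\mathcal E$ the ratio $|p|/\|c'\|^2=|\langle v_n,v_n\rangle|/\|v_n\|^2$ has a positive limit, so Lemma \ref{bm} applies.

{\it Step 2: $\mathcal E\neq\emptyset$.} The closed chains of $q$ reflections form an analytic subset of $(S/2\pi\zz)^q\times M^q$. Near the real orbits it is a curve, since $F$ is the shift by $q(h-t)$. So the strip $\mcr$ is mapped to an irreducible component $\Gamma$ of dimension one. By (\ref{du}) and (\ref{twist}), $d\theta^2$ extends to a meromorphic quadratic differential on $\Gamma$.

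Suppose that $\mathcal E=\emptyset$. Then the path converges to a point of $\Gamma$. By the above principle it is a smooth point at which all $\rho_n\neq0$, $\theta$ is a local coordinate, and $z_0'\neq0$. Hence $z(\cdot,t)$ extends holomorphically through the endpoint $\theta_*\in\partial\mcr$ of the path.

The map $F$ is holomorphic near $z(\theta_*,t)$ and fixes the curve $z(\cdot,t)$ pointwise. By (\ref{twist}), it has the form required in Lemma \ref{prop}, in suitable coordinates with $x=\theta$ on this curve. Apply that lemma to $z(\theta,t+\eta/q)$. It shows that $z$ extends through $(\theta_*,t)$ as a function of two variables. This contradicts Theorem \ref{wall} and real symmetry.

{\it Step 3: the clocks agree.} By Step 1 and Lemma \ref{bm}(i), $|\rho_n|^{-1}\leq e^{o(\tau)}$ for all $n$. By (\ref{du}), $\|DF\|\leq e^{o(\tau)}$. Then (\ref{twist}) gives $\|z_0'\|\leq e^{o(\tau)}$, and (\ref{du}) gives $|du_n/d\theta|\leq e^{o(\tau)}$.

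The Euclidean quadratic variation of $u_n$ after time $\tau$ is therefore at most $e^{-2\tau+o(\tau)}$. So $u_n$ lies within $e^{-\tau+o(\tau)}$ of its limit. For $n\in\mathcal E$ its distance to $\partial S$ is $e^{-\tau_n+o(\tau_n)}$. Hence $\tau_n=\tau-o(\tau)$ for every $n\in\mathcal E$.

{\it Step 4: the contradiction.} By Step 3 and Lemma \ref{bm}(ii), for every $B$ the set of times at which $B^{-1}\leq|p(u_n)|\leq B$ for some $n\in\mathcal E$ has density zero. Hence there are a sequence of times tending to infinity and a partition $\mathcal E=A\sqcup Z$ such that along this sequence
$$\rho_n^{-3}\to\infty\ \text{ for }n\in A,\qquad \rho_n^{-3}\to0\ \text{ for }n\in Z .$$
The billiard map commutes with the shift of $s$ by $2\pi/\nu$, so $u_{n+q/\nu}=u_n+2\pi/\nu$. Thus $A$ and $Z$ are invariant under the shift by $q/\nu$.

Divide (\ref{trace}) by $\prod_{n\in A}\rho_n^{-3}$. We get that $G_{A,Z}\to0$ along the sequence. But $G_{A,Z}$ converges along the whole path, by Step 1. It is not identically zero, by Lemma \ref{pattern}, and there are only finitely many pairs $(A,Z)$. So its limit is non-zero. This contradiction proves Theorem \ref{nat}. \qed

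\subsection{Proof of Theorem \ref{main}}

Let an integrable oval have finite class. We first prove (\ref{neh}). Put $\Phi=|k|^{1/2}+|p|^{1/2}$, and suppose that $d\Phi$ is unbounded. The usual rescaling argument gives points $s_j$ and disks in $S$ centered at them with the following properties: their radii $r_j$ are less than $1$, $r_j\Phi(s_j)\to\infty$, and $\Phi\leq2\Phi(s_j)$ on the $j$-th disk.

Rescale $s-s_j$ by $\Phi(s_j)$. Along a subsequence, the rescaled $k$ and $p$ tend to bounded entire functions, that is, to constants $(k_\infty,p_\infty)\neq(0,0)$. By (\ref{gram}), $(k_\infty-p_\infty)p_\infty^2=0$, so $k_\infty\neq0$. The limit of the scalar equation (\ref{ode}) has the solution $\sin(\sqrt{k_\infty}\,x)$. All solutions of (\ref{ode}) are linear forms in $c$. By Hurwitz's theorem some of them have arbitrarily many zeros in $S/2\pi\zz$. This contradicts the finiteness of the class.

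If $\sigma=\infty$, then $p$ is a bounded entire function, and the oval is a circle.

Let $\sigma<\infty$. The ratios of the coordinates of $c$ take each value at most $m$ times on the annulus $S/2\pi\zz$. So they have bounded Nevanlinna characteristic. Since $\langle c,c\rangle=1$, the squares of the coordinates are rational functions of these ratios. Hence the coordinates themselves have bounded characteristic, and $c$ has finite non-tangential limits almost everywhere. By Theorem \ref{nat}, $\partial S$ is not a natural boundary. By Theorem \ref{cont}, the oval is a conic. \qed

\section{Open problems}

{\bf Problem 1.} Remove the assumption on the class from Theorem \ref{main}. By Theorems \ref{cont} and \ref{nat}, it suffices to show that every integrable oval satisfies (\ref{neh}) and, when $\sigma<\infty$, that $c$ has non-tangential limits almost everywhere on $\partial S$.

\medskip\noindent
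{\bf Problem 2.} Show that on $\Sigma$ a continuous foliation by caustics near the boundary implies analytic integrability, as it does in the Euclidean plane \cite{oa1,oa2}.

\medskip\noindent
{\bf Problem 3.} Does Theorem \ref{main} hold when the integral is given only near one invariant circle away from the boundary? Lemma \ref{quiet} and Section 4 use the limit $h\to0$ in an essential way.

\end{document}
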